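\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand\AA{\mathbb{A}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\KK{\mathbb{K}}
\newcommand\EE{\mathbb{E}}
\newcommand\Gm{\mathbb{G}_{\mathrm m}}
\newcommand\kbar{{\overline k}}
\newcommand\oo{\mathfrak{o}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fB{\mathfrak{B}}
\newcommand\fb{\mathfrak{b}}
\newcommand\OO{\mathcal{O}}
\newcommand\LL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\cW{\mathcal{W}}
\newcommand\cV{\mathcal{V}}
\newcommand\cN{\mathcal{N}}
\newcommand\cK{\mathcal{K}}
\newcommand\cE{\mathcal{E}}
\newcommand\cU{\mathcal{U}}
\newcommand\sX{\mathsf{X}}
\newcommand\sY{\mathsf{Y}}
\newcommand\sZ{\mathsf{Z}}
\newcommand\sM{\mathsf{M}}
\newcommand\sP{\mathsf{P}}
\newcommand\sn{\mathsf{n}}
\newcommand\se{\mathsf{e}}
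\newcommand\Nm{\mathbf{N}}
\newcommand\pp{\mathbf{p}}
\newcommand\ba{\mathbf{a}}
\newcommand\bc{\mathbf{c}}
\newcommand\zz{\mathbf{z}}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\vol{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{terminology}{Terminology}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Quadratic polynomials and norms over number fields]
{Strong approximation for quadratic polynomials represented by norms
over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K/k$ be any extension of number fields, and let $P(t)$ be a separable quadratic polynomial over $k$. We prove strong approximation with Brauer--Manin obstruction for the variety $P(t)=N_{K/k}(\zz)$ off a single place of $k$. This place may be finite or infinite; it is subject to a local condition, which is necessary in the infinite case. We also obtain the optimal exponent for the number of integral values of $t$, and we treat polynomials in several variables that are quadratic in one of them. The proof combines descent with a spectral estimate for a graph on the integers of the algebra $k[t]/(P(t))$.
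\end{abstract}

\subjclass[2020]{14G12 (11D57, 11N32, 14F22)}

\maketitle

\tableofcontents

\section{Introduction}

Fix an extension $K/k$ of number fields of degree $n$ and a polynomial $P(t)$ over $k$. Is there an integer of $k$ at which $P(t)$ is the norm of an integer of $K$, and can one prescribe congruence conditions? These are questions about the affine hypersurface $X\subset\AA^{n+1}_k$ with equation
\begin{equation}\label{eq:X}
P(t)=N_{K/k}(\zz).
\end{equation}

For rational solutions, a conjecture of Colliot-Th\'el\`ene \cite{CT03} predicts that the Brauer--Manin obstruction accounts for all failures of the Hasse principle and weak approximation on a smooth proper model of $X$. Among the known cases are Ch\^atelet surfaces \cite{CSS87} and products of linear polynomials over $\QQ$ \cite{HBS02,BM17}. For irreducible quadratic $P(t)$, Derenthal, Smeets and Wei \cite[Theorem~2]{DSW15} proved the conjecture for $k=\QQ$ and every $K$, using analytic work of Browning and Heath-Brown \cite{BHB12}. Over other ground fields, they treated quartic extensions in which $P(t)$ splits. Their theorem over $\QQ$ was extended to general fibrations by Browning and Schindler \cite{BS19}. The corresponding result of Harpaz, Wei and Wittenberg over number fields \cite{HWW22} requires the fiber over $P(t)=0$ to be split by a quadratic extension.

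Much less is known about integral solutions. Derenthal and Wei \cite[Question~1.3]{DW17} asked whether the Brauer--Manin obstruction also controls strong approximation on $X$, off an archimedean place at which $t$ is unbounded. For quadratic $P(t)$, this is known if $n=2$ \cite{CTX09}, and if $n=4$ and $P(t)$ is irreducible over $k$ and split in $K$ \cite[Theorem~1.1]{DW17}. Both cases reduce to affine quadrics. For results that assume Schinzel's hypothesis, see \cite{CWX18,Mit18}.

\medskip

We answer this question for all separable quadratic polynomials in one variable, without any restriction on $k$ or $K$. The omitted place may also be finite.

\begin{theorem}\label{thm:main}
Let $K/k$ be an extension of number fields, let $P(t)\in k[t]$ be separable of degree $2$, and let $v_0$ be a place of $k$. Assume that
\begin{itemize}
\item[(a)] $K$ has a place of local degree $1$ above $v_0$, or
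\item[(b)] $v_0$ is real and the leading coefficient of $P(t)$ is positive at $v_0$.
\end{itemize}
Then $X(k)$ is dense in the image of $X(\AA_k)^{\Br_1(X)}$ in $X(\AA_k^{v_0})$.

For an arbitrary place $v_0$, the closure of $X(k)$ contains the image of every point of $X(\AA_k)^{\Br_1(X)}$ for which $|t|_{v_0}$ exceeds a constant depending only on $P(t)$, $n$ and $v_0$.
\end{theorem}

For archimedean $v_0$, the assumption says exactly that $t$ is unbounded on $X(k_{v_0})$, and it cannot be dropped (Remark~\ref{rem:necessary}). Since (a) holds at infinitely many finite places, Theorem~\ref{thm:main} contains \cite[Theorem~2]{DSW15} for separable $P(t)$, now over every number field.

\begin{cor}\label{cor:rational}
For $K/k$ and $P(t)$ as in Theorem~\ref{thm:main}, the rational points of any smooth proper model of $X$ are dense in its Brauer--Manin set.
\end{cor}

Let $L=k[t]/(P(t))$, let $\eta\in L$ be the class of $t$, and let $A=L\otimes_kK$. Descent leads to the varieties $Y_\rho\subset\AA^1_k\times R_{A/k}(\AA^1_A)$, for $\rho\in L^\times$, defined by
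\begin{equation}\label{eq:Y}
t-\eta=\rho N_{A/L}(y).
\end{equation}
Most of this paper is devoted to the following result about them.

\begin{theorem}\label{thm:torsor}
Let $P(t)$ be separable of degree $2$, and let $v_0$ be a place with
\begin{equation}\label{eq:local}
\rho\in k_{v_0}^\times\cdot N_{A/L}\bigl((A\otimes_kk_{v_0})^\times\bigr).
\end{equation}
Then every non-empty open subset of $Y_\rho(\AA_k^{v_0})$ contains rational points. As $B\to\infty$, these points yield at least $B^{1-o(1)}$ values of $t$ whose normalized absolute value at $v_0$ is at most $B$.
\end{theorem}

For a relatively compact open set there are only $O(B)$ such values, so the exponent is optimal. In Section~\ref{sec:more}, we extend Theorem~\ref{thm:main} to certain polynomials of arbitrary degree, and we prove an integral counterpart of \cite[Corollary~2]{DSW15} in which no obstruction occurs.

\begin{theorem}\label{thm:several}
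Let $P\in k[t_1,\dots,t_s]$ be geometrically irreducible, of degree $2$ in $t_1$ and of any degree in the other variables. Let $X$ be defined by $P=N_{K/k}(\zz)$, and let $v_0$ satisfy~\textup{(a)}. Then $X^{\mathrm{sm}}(k)$ is dense in the image of $X^{\mathrm{sm}}(\AA_k)$ in $X(\AA_k^{v_0})$.
\end{theorem}

To prove Theorem~\ref{thm:torsor}, we write $t-\eta$ as a product of two norms. This turns \eqref{eq:Y} into the condition that two vectors have determinant $1$. In contrast to \cite{BHB12}, there is no denominator of $t$ over which to average. Instead, we multiply both vectors by a common product of many small primes and obtain a graph of large degree. We show that its adjacency operator is close to an operator that only sees averages over narrow sectors. These averages can be estimated by the method of Matom\"aki and Radziwi\l\l\ \cite{MR16}.

The use of divisibility graphs for binary problems goes back to \cite{Tao16,HR21,Pil23}. From the preprints \cite{OAI26a,OAI26b} on shifted primes we take three ideas: to carry a long list of shared primes, to compare with a model in which these primes are independent, and to subtract operators that share fewer primes. A determinant graph with a random line modulo each prime appears in \cite{OAI26b}; see also \cite{Wal26} for divisor sums. We use none of the results of these papers. Our comparison with the independent model rests on a different argument, which bounds the influence of single primes (Proposition~\ref{prop:moment}).

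We do not obtain an asymptotic formula. The method is bilinear, and it leaves Colliot-Th\'el\`ene's conjecture and the question of Derenthal and Wei open for general polynomials of higher degree.

\begin{terminology}
We write $\AA_k$ for the adeles of $k$, and $\AA_k^{v_0}$ for the adeles with the component at $v_0$ omitted. For a $k$-variety $V$ with smooth locus $V^{\mathrm{sm}}$, the group $\Br_1(V)$ consists of the Brauer classes that vanish over $\kbar$, and $\Br_0(V)$ of those that come from $k$. The set $V(\AA_k)^{\Br_1(V)}$ consists of the adelic points at which the local invariants of every class in $\Br_1(V)$ sum to zero.
\end{terminology}

\section{Universal torsors}

In this section, we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:torsor}. Let $c_P$ be the leading coefficient of $P(t)$. Every pair $(\rho,\xi)\in L^\times\times K^\times$ with
\begin{equation}\label{eq:pair}
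c_PN_{L/k}(\rho)=N_{K/k}(\xi)
\end{equation}
defines a morphism $Y_\rho\to X$ by $(t,y)\mapsto(t,\xi N_{A/K}(y))$.

\begin{prop}\label{prop:descent}
Let $P(t)$ be separable of degree at least $2$. Every point of $X(\AA_k)^{\Br_1(X)}$ lifts to $Y_\rho(\AA_k)$ for some solution $(\rho,\xi)$ of \eqref{eq:pair}.
\end{prop}

\begin{proof}
By \cite[Proposition~2, Remark~2]{DSW15}, $X$ is smooth, $\kbar[X]^\times=\kbar^\times$, the group $\Pic(X_\kbar)$ is free of finite rank, and \eqref{eq:pair} is soluble if a universal torsor exists. On such a variety, a point of $X(\AA_k)^{\Br_1(X)}$ lifts to an adelic point of some torsor of any given type \cite[Theorem~3]{Sko99}. In particular, \eqref{eq:pair} is soluble. Torsors of the same type are twists of each other. Hence it suffices to show that the maps $Y_\rho\to X$ are torsors under a torus and form a family that is closed under twisting.

Let $G'\subset R_{L/k}\Gm\times R_{K/k}\Gm$ be the torus on which the two norms to $k$ agree. Let $G$ be the kernel of $(N_{A/L},N_{A/K}):R_{A/k}\Gm\to G'$, which is a torus. Over $\kbar$, our equations read
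\[
t-\eta_i=\rho_i\prod_jy_{ij},\qquad z_j=\xi_j\prod_iy_{ij}.
\]
Consider the open set where $t\neq\eta_i$ for all $i\ne i_0$. Here the $y_{ij}$ with $i\neq i_0$ are invertible, are subject only to their row products, and determine the $y_{i_0j}$. So $Y_\rho\to X$ is a $G$-torsor. By Hilbert's Theorem~90, every class in $H^1(k,G)$ comes from $G'(k)$, and twisting multiplies $(\rho,\xi)$ by an element of $G'(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We lift the given point to some $Y_\rho$ and check \eqref{eq:local}. In case (a), the norm $N_{A/L}$ is surjective at $v_0$. If (b) holds and (a) does not, then $N_{K/k}(\xi)$ is positive at $v_0$, and hence so is $N_{L/k}(\rho)$. Then $\rho$ or $-\rho$ is an $n$-th power in $L\otimes k_{v_0}$, and thus a norm. Finally, if $|t|_{v_0}$ is large, then $1-\eta/t$ is an $n$-th power, and \eqref{eq:local} follows from \eqref{eq:Y}.
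\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rational}]
The group $\Br_1(X)/\Br_0(X)$ is finite. By \cite[Proposition~1.1]{CTS00}, $X(\AA_k)^{\Br_1(X)}$ is therefore dense in the Brauer--Manin set of a smooth compactification. To approximate at finitely many places, apply Theorem~\ref{thm:main} with any other place $v_0$ that splits in $K$.
\end{proof}

\begin{remark}\label{rem:necessary}
If $v_0$ is archimedean and both (a) and (b) fail, then $t$ is bounded on $X(k_{v_0})$. The rational points in a compact subset of $X(\AA_k^{v_0})$ then have only finitely many values of $t$. As $X(\AA_k)^{\Br_1(X)}$ is open, density fails unless this set is empty.
\end{remark}

\section{A determinant equation}\label{sec:setup}

We begin the proof of Theorem~\ref{thm:torsor}, which ends in Section~\ref{sec:comparison}. Implied constants, and small constants $c>0$, depend only on the data of that theorem.

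\medskip\noindent\textbf{Lattices and parameters.}
Let $S_0$ consist of $v_0$ and the archimedean places, let $\oo$ be the ring of $S_0$-integers, and let $\KK=\prod_{v\in S_0}k_v$. For a $k$-vector space $W$, we give $W_\KK=W\otimes_k\KK$ a maximum norm $|\cdot|$. We write $\Nm$ for the norm of an ideal, and also for the factor by which an element of $\KK^\times$ scales Haar measure. The notation $a\preceq b$ means $|a/b|\ll1$.

A \emph{cube} of side $\delta$ is a real cube of side $\delta$, multiplied by a $v_0$-adic ball of radius $\asymp\delta$ if $v_0$ is finite. Smooth functions are locally constant at a finite place. A vector in a free $\oo$-module is \emph{primitive} if it is non-zero modulo every prime. The \emph{mesh} of a lattice is the infimum of the diameters of its fundamental domains.

By the unit theorem and the finiteness of the class group, an ideal $\fq$ contains $O(\Nm b/\Nm\fq)$ non-zero elements $a\preceq b$. For the same reasons, $b^{-1}\fq$ has mesh $O((\Nm\fq/\Nm b)^c)$ if $\Nm\fq\le\Nm b$. Both facts also hold in the field factors of $L$ and $A$.

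Let $\omega\in\KK^\times$ be a large $n$-th power at $v_0$, and $1$ at the other places. Put $\sX=\Nm(\omega)^2$, $\LL=\log\sX$, $\ell=\log\LL$, and
\begin{gather*}
r=\lfloor\ell\rfloor,\qquad m=\lfloor\ell^{3/2}\rfloor,\qquad R=\lfloor\LL^{1/10}\rfloor,\qquad J=\lfloor\LL^{1/4}\rfloor,\qquad \epsilon=2^{-m/2},\\
Q=\exp(\ell^{7/4}),\qquad H=\exp(\LL^{1/5}),\qquad z_1=e^{\ell},\quad z_2=e^{\ell^3},\quad z_3=e^{\ell^5}.
\end{gather*}
A quantity is \emph{negligible} if it is $O(e^{-c\ell^2})$. It stays so after multiplication by $Q^{O(1)}$. Note that $\ell^{O(m)}=Q^{o(1)}$ and $z_2^{O(m)}=z_3^{o(1)}$, and that $\binom Rr^{-1}$ is negligible.

Call a set of diameter $O(1)$ \emph{regular} if, for all $\delta\le1$, the points within $\delta$ of both the set and its complement have volume at most $Q^{O(1)}\delta$. This holds for sets defined by boundedly many real polynomial inequalities of bounded degree, together with $v_0$-adic conditions that are constant on balls of radius $Q^{-O(1)}$. For a lattice of mesh $\delta$, the number of points in a regular set, multiplied by the covolume, is the volume of the set up to $O(Q^{O(1)}\delta)$.

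We use \emph{Brun's sieve} in the following form. Suppose that, for each modulus of norm $\sX^{o(1)}$, the proportion of a weighted set in each residue class is a product of local densities, up to $O(\sX^{-c})$. Impose a congruence condition to one such modulus. Modulo each other prime of norm at most $2z_3$, exclude some classes, where the excluded densities sum to at most $\LL^{1/3}$. Then the remaining proportion is the product of the local densities, up to $O(e^{-\sqrt\LL})$. This follows by truncating inclusion--exclusion at $2\lceil\sqrt\LL\rceil$ primes and at one more.

\medskip\noindent\textbf{Local conditions.}
Fix a point $(t_v,y_v)_{v\ne v_0}$ of the given open set. Multiplying $t,\eta,\rho$ by a common element of $k^\times$, we may assume three things: $\eta$ is integral over $\oo$; the element $t_v$ is integral for $v\notin S_0$; and $\rho N_{A/L}(y_{v_0})=1$ for some $y_{v_0}$.

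Let $\OO=\oo[\eta]$, and let $\OO_A$ be the integral closure of $\oo$ in $A$. Choose a finite set $\Sigma$ of primes of $\oo$, containing those of norm at most $4$, outside which $\rho$ is a unit and $\OO$, $\OO_A$ are \'etale. If $\Sigma$ is large enough, we need solutions of \eqref{eq:Y} that are integral outside $\Sigma\cup S_0$ and close to $y_v$ for $v\in(\Sigma\cup S_0)\setminus\{v_0\}$. As $Y_\rho$ is smooth and geometrically integral, we may take these $y_v$ invertible.

Let $\mathfrak m$ be a high power of the product of the primes in $\Sigma$. For $\fp\in\Sigma$, put $\cU_\fp=1+\mathfrak m\OO_{A,\fp}$. Then $N_{A/L}(\cU_\fp)\subset\OO_\fp^\times$, and it is enough to achieve $y\in y_\fp\cU_\fp$.

A bar denotes the non-trivial automorphism of $L/k$ and the induced automorphism of $A$. Put $\Nm_L(x)=\Nm(x\bar x)$, and define $[x,x']$ by
\[
x\bar x'\in k-[x,x']\,\eta .
\]
This is a unimodular alternating form on $\OO$, and $[\gamma x,\gamma x']=\gamma\bar\gamma[x,x']$.

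Put $(\rho_1,y_{1,v})=(\rho,y_v)$ and $(\rho_2,y_{2,v})=(1,1)$. Let $\se_{j,v}=\rho_jN_{A/L}(y_{j,v})$ and $\se_j=(\se_{j,v})_{v\in S_0}$. Thus $\se_1=\se_2=1$ at $v_0$, while $[\se_1,\se_2]=1$ at the other places. Choose a $\KK$-linear form $s$ on $L_\KK$ with $s(\se_1)=s(\se_2)=1$. Choose small cubes $\cN_j\subset L_\KK^\times$ around $\se_j$, equal or disjoint, on which $|s-1|\le1/10$.

\medskip\noindent\textbf{Labels.}
By Chebotarev's theorem, there are $\gg z_i/\log z_i$ primes of $k$ with norm in $[z_i,2z_i]$ that split completely in $A$ and are generated by the norm of an algebraic integer $\varpi\in A$ with $\varpi\equiv1\bmod\mathfrak m$. We take $\varpi$ to be prime in one fixed field factor and $1$ in any other. Using units, we give it comparable archimedean absolute values in that factor.

By the pigeonhole principle, there is a subset $\cP_i$ of at least $z_i\ell^{-O(1)}$ of these primes on which $|\varpi/\varpi'-1|\le\ell^{-2}$. We call the members of $\cP_1,\cP_2,\cP_3$ \emph{labels} of type $1,2,3$. We identify a label with its generator $p=\pi_p\bar\pi_p$, where $\pi_p=N_{A/L}(\varpi_p)\in\OO$. We have
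\[
\ell^{-O(1)}\le V_i:=\sum_{p\in\cP_i}\frac1{\Nm p+1}\le1 .
\]
For a set $S$ of labels, $\varpi_S$, $\pi_S$ and $p_S$ denote the corresponding products. Exchanging $O(m)$ labels for others of the same types changes such a product by a factor $1+o(1)$.

Fix a product $\varpi_0$ of $r,m,m$ elements $\varpi_p$ of types $1,2,3$. Put $\gamma_0=N_{A/L}(\varpi_0)$ and $\sZ=\sX/\Nm_L(\gamma_0)=\sX^{1-o(1)}$.

\medskip\noindent\textbf{Weights.}
Let $w\ge0$ be a smooth function on $A_\KK$, supported close to $1$, with $w(1)>0$. Let $w^\sharp$ be the density of the image of $w(y)\,dy$ under the submersion $N_{A/L}$. Put $a_j=\omega^{1/n}(y_{j,v})_{v\in S_0}/\varpi_0$. For $\alpha\in\OO$, define
\[
g_j(\alpha)=\sum_{\rho_jN_{A/L}(y)=\alpha}w(y/a_j),\qquad
g_j^\sharp(\alpha)=w^\sharp\Bigl(\frac{\alpha\gamma_0}{\omega\se_j}\Bigr)\prod_{\fp\in\Sigma}1_{\se_{j,\fp}N_{A/L}(\cU_\fp)}(\alpha).
\]
Here $y\in A$ is integral outside $\Sigma\cup S_0$ and lies in $y_{j,\fp}\cU_\fp$ for $\fp\in\Sigma$.

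Call $\alpha$ \emph{sifted} if it is a unit at all primes outside $\Sigma$ of norm at most $2z_3$. Choose $c_j\le\ell^{O(1)}$ so that the sums of $c_jg_j$ and $g_j^\sharp$ over sifted elements have the same main term in Brun's sieve. Let $f_j$ and $f_j^\sharp$ be the restrictions of $c_jg_j$ and $g_j^\sharp$ to the primitive sifted elements.

An ideal has $O(1)$ generators in any translate of a fixed compact subset of $A_\KK^\times$ or $L_\KK^\times$. Hence $g_j(\alpha)$ is bounded by a fixed power of the number of divisors of $\alpha\bar\alpha$. The sum of any fixed power of this number over the supports of $g_j$ and $g_j^\sharp$ is at most $\sZ\LL^{O(1)}$.

A \emph{configuration} is a set of $R,2m,2m$ labels of types $1,2,3$. Two configurations $S,S'$ are \emph{adjacent} if $S\setminus S'$ has $r,m,m$ labels of these types. For a small constant $\delta_0$, choose $\lambda_1\in L_\KK^\times$ to maximize the number of $R$-subsets $S_1\subset\cP_1$ with $|\pi_{S_1}/\lambda_1-1|\le\delta_0$. Let $\cS_1$ be the family of those with $|\pi_{S_1}/\lambda_1-1|\le2\delta_0$. Let $\cS$ be the family of configurations $S$ with $S\cap\cP_1\in\cS_1$. By maximality, a positive proportion of the members of $\cS$ have all their adjacent configurations in $\cS$.

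Put $\lambda=\omega\pi_S/\gamma_0$ for one fixed $S\in\cS$, and put
\[
\Omega=\lambda(\cN_1\cup\cN_2),\qquad \sM=\#\cS\cdot\sZ .
\]
Define $F_j(\alpha\pi_S)=f_j(\alpha)$ for $S\in\cS$ and primitive sifted $\alpha$, and $F_j=0$ elsewhere. Define $F_j^\sharp$ from $f_j^\sharp$ in the same way. If $\delta_0$ and the support of $w$ are small, these functions are supported on primitive points of $\lambda\cN_j$. Their second and fourth moments are at most $\sM\LL^{O(1)}$.

For primitive $x\in\OO$, let $S(x)=\{p:\pi_p\mid x\}$. Put $T(x,x')=\Theta^{-1}$ if $S(x)$ and $S(x')$ are adjacent configurations and $[x,x']=p_{S(x)\cap S(x')}$. Otherwise put $T(x,x')=0$. Here
\[
\Theta=\binom Rr\frac{(2m)!^2(V_2V_3)^m}{m!^6}.
\]
We write $T(F,G)=\sum T(x,x')F(x)\overline{G(x')}$, and likewise for other matrices. With $\gamma=\pi_{S\setminus S'}$ and $\gamma'=\pi_{S'\setminus S}$, we have
\begin{equation}\label{eq:unfold}
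T(F_1,F_2)=\Theta^{-1}\sum_{S,S'\in\cS\text{ adjacent}}\ \sum_{[\alpha_1\gamma,\alpha_2\gamma']=1}f_1(\alpha_1)f_2(\alpha_2).
\end{equation}
Each configuration is adjacent to $\asymp\Theta\,\Nm_L(\gamma_0)V_1^r/r!$ others.

\begin{prop}\label{prop:main}
We have $T(F_1^\sharp,F_2^\sharp)\ge\sM\exp(-O(\ell\log\ell))$.
\end{prop}

\begin{prop}\label{prop:error}
We have $|T(F_1,F_2)-T(F_1^\sharp,F_2^\sharp)|\le\epsilon\,\sM\LL^{O(1)}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:torsor}]
Since $m\sim\ell^{3/2}$, the main term dominates. So one of the inner sums in \eqref{eq:unfold} is at least $\sX^{1-o(1)}$. For each of its non-zero terms, we have $\alpha_1\gamma\cdot\overline{\alpha_2\gamma'}=t-\eta$ with $t\in\oo$ and $t\preceq\omega^2$. Write $\alpha_j=\rho_jN_{A/L}(y_j)$ as in the definition of $g_j$. Then
\[
y=y_1\varpi_{S\setminus S'}\cdot\overline{y_2\varpi_{S'\setminus S}}
\]
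solves \eqref{eq:Y}. It satisfies all the local conditions if the support of $w$ is small. By the divisor bound, each $t$ contributes at most $\sX^{o(1)}$ to the sum. It remains to choose $\omega$ so that $\sX$ is comparable to a small constant multiple of $B$.
\end{proof}

A \emph{frame} is a pair $(x,x^*)\in\OO^2$ with $[x,x^*]=1$. For $x\in\Omega$, its \emph{slope} is $\theta=s(x^*/\lambda)/s(x/\lambda)$. Modulo $\oo$, the slope depends only on $x$.

\begin{lemma}\label{lem:frames}
Let $C\subset\cN_j$ and $C'\subset\KK$ be cubes in a fixed bounded set. The number of frames with $x\in\lambda C$ and $\theta\in C'$ that reduce to a given frame modulo $\fq$ is
\[
c_0\Nm_L(\lambda)\Bigl(\frac{\vol C\vol C'}{\#\SL_2(\oo/\fq)}+O(\sX^{-c})\Bigr),
\]
uniformly in $\fq$, with a constant $c_0>0$. The same holds with $\omega$ in place of $\lambda$.
\end{lemma}

\begin{proof}
Let $G=\SL_2(\KK)$, and let $\Gamma(\fq)\subset\SL_2(\oo)$ be the principal congruence subgroup. We use the mean ergodic theorem in the following form \cite[Theorem~4.5 and Section~5]{GN12}. There is $\kappa>0$ such that, uniformly in $\fq$ and in bounded Borel sets $\mathcal R\subset G$, convolution with $1_{\mathcal R}$ has norm $O((\vol\mathcal R)^{1-\kappa})$ on the functions of mean zero in $L^2(G/\Gamma(\fq))$.

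Identify the pairs in $L_\KK^2$ of determinant $1$ with $G$. Haar measure is then $dx\,d\theta$. Let $\mathcal R$ be the region in the statement. Multiplication on either side by an element within $\delta$ of $1$ moves $(x/\lambda,\theta)$ by at most $H^{O(1)}\delta$, because $|(\lambda/\omega)^{\pm1}|\le H$.

Let $\varphi$ be the normalized indicator function of such a symmetric neighborhood of $1$. Then $1_{\mathcal R}$ lies between $\varphi*1_{\mathcal R^-}*\varphi$ and $\varphi*1_{\mathcal R^+}*\varphi$, for sets $\mathcal R^\pm$ of volume $\vol\mathcal R+O(H^{O(1)}\delta\,\Nm_L\lambda)$. The sum of either function over a coset of $\Gamma(\fq)$ is a matrix coefficient of the convolution operator between two periodizations of $\varphi$. These have integral $1$ and $L^2$-norm $\delta^{-O(1)}$. Hence the sum is
\[
\vol\mathcal R^\pm/\vol(G/\Gamma(\fq))+O\bigl(\delta^{-O(1)}\Nm_L(\lambda)^{1-\kappa}\bigr).
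\]
As $\Nm_L(\lambda)=\sX^{1+o(1)}$, we conclude by taking for $\delta$ a small power of $1/\sX$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Fix adjacent $S,S'$. We count the frames $(x,x^*)=(\alpha_1\gamma,\alpha_2\gamma')$ by Lemma~\ref{lem:frames}, with $\omega$ in place of $\lambda$. If $x/\omega$ is near $\se_1$ and $\theta$ is near $1$, then $x^*/\omega$ is near $\se_2$. So both weights $w^\sharp$ are $\gg1$.

The conditions at $\fp\in\Sigma$ are open, do not depend on $\gamma,\gamma'$, and are satisfied by $(t_\fp-\eta,1)$. At a label $p$ dividing $\gamma\gamma'$, the density is $(1+O(1/\Nm p))/\Nm p$. At any other sifting prime, it is at least $1-4/(\Nm\fp+1)$. Primitivity is automatic. By Brun's sieve, the inner sum for $f_1^\sharp,f_2^\sharp$ is therefore at least $\ell^{-O(1)}\sZ/\Nm_L(\gamma_0)$. Summing over $S,S'$ gives the lower bound $\ell^{-O(1)}\sM V_1^r/r!$.
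\end{proof}

\section{Norms in narrow sectors}

We show that $F_j-F_j^\sharp$ has small mean on almost all narrow sectors. Fix a character $\psi$ of $\KK$ that is non-trivial on each factor.

\begin{lemma}\label{lem:weyl}
Let $A'$ be $A$ or $L$, and let $w_0$ be a fixed smooth function on $A'_\KK$ supported near $1$. Let $\Gamma$ be a coset of a lattice in $A'_\KK$ of mesh at most $\sX^{-c_1}$. Let $\tau\in A'_\KK$ with $|\tau|\le\sX^3$. Then the sum of $w_0(y)\psi(\Tr(\tau\log y))$ over $\Gamma$, multiplied by the covolume, differs from the integral by $O(\sX^{-c})$, where $c>0$ depends on $c_1>0$.
\end{lemma}

\begin{proof}
Put $\delta=\sX^{-c_1/4}$. For $|\tau|\le\delta^{-3}$, we have a Riemann sum with error $O(\delta)$. Otherwise, the integral is $O(\delta)$, and we choose $j=O(1)$ with $\delta^{-2}<|\tau|\delta^j\le\delta^{-3}$.

Apply van der Corput's differencing $j$ times, with lattice vectors $h_1,\dots,h_j$ of size $O(\delta)$. This bounds the $2^j$-th power of the normalized sum by an average of smoothly weighted sums of $\psi(\Tr(\tau'\phi(y)))$. Here $\tau'=\tau h_1\cdots h_j$, and $\phi$ is analytic with $\phi(y)=\pm(j-1)!\,y^{-j}+O(\delta)$, an estimate that may be differentiated.

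Since $|\tau'|\ll\delta^{-3}$, each of these sums is within $O(\delta)$ of its integral. That integral is $O(1/|\tau'|)$, as $\phi$ is uniformly a local isomorphism. Finally, $|\tau'|\gg\delta^{-1}$ unless some $h_i$ has a component of size at most $\delta^{1+1/j}$. This happens for a proportion $O(\delta^{1/j})$ of the vectors.
\end{proof}

For a function $h$ on $\OO$ supported near some $\lambda'\in L_\KK^\times$, write $x=\lambda'\exp(\zeta_1+\zeta_2\eta)$, and put
\[
\widehat h(\tau)=\sum_xh(x)\psi(\tau_1\zeta_1+\tau_2\zeta_2),\qquad\tau\in\KK^2.
\]

\begin{lemma}\label{lem:model}
Let $f$ be the restriction of $f_j-f_j^\sharp$ to a residue class modulo an ideal $\fq$ of norm $Q^{O(1)}$. If $\cE\subset\{|\tau|\le\sX^2\}$ has volume at most $\sX^{o(1)}$, then $\int_\cE|\widehat f|^2\ll\sZ^2z_3^{-1/3}$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the truncated inclusion--exclusion sum in Brun's sieve that majorizes the indicator function of the sifted elements. Write $f=f'+f''$, where $f'$ is the restriction of $(c_jg_j-g_j^\sharp)\sigma$ to the residue class.

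The sum $\widehat{f'}$ is a combination of $\sX^{o(1)}$ sums as in Lemma~\ref{lem:weyl}. By the definition of $w^\sharp$, they all have the same integral $W(\tau)$, which is a Schwartz function. Thus
\[
\widehat{f'}=\kappa W+O(\sZ\sX^{-c}),
\]
where $\kappa$ is the difference of two truncated sums of densities.

For $\fp\in\Sigma$, the map $\rho_jN_{A/L}$ sends the uniform measure on $y_{j,\fp}\cU_\fp$ to that on $\se_{j,\fp}N_{A/L}(\cU_\fp)$. For $\fp\notin\Sigma$, it sends the uniform measure on $\OO_{A,\fp}^\times$ to that on $\OO_\fp^\times$. By the choice of $c_j$, the two main terms in Brun's sieve therefore agree on each class modulo $\fq$. So $|\kappa|\le\sZ\ell^{O(1)}e^{-\sqrt\LL}$, which suffices for $f'$.

The function $f''$ is supported on $O(\sZ/z_3)$ elements. Indeed, such an element is either not sifted and has $\sigma\ge1$, or it is divisible by a prime of $\oo$ of norm greater than $2z_3$. The divisor bounds and Cauchy--Schwarz give $\|f''\|_2^2\le\sZ z_3^{-1/2}\LL^{O(1)}$.

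Let $h$ be a fixed smooth majorant of the region supporting $f''$, restricted to $\OO$. By duality, Schur's test and Lemma~\ref{lem:weyl},
\[
\int_\cE|\widehat{f''}|^2\le\|f''\|_2^2\,\sup_{\tau\in\cE}\int_\cE|\widehat h(\tau-\tau')|\,d\tau'\ll\|f''\|_2^2\,\sZ(1+\sX^{-c}\vol\cE).\qedhere
\]
\end{proof}

A \emph{sector} is a subset of $\lambda\cN_j$ that is regular in the linear coordinates
\begin{equation}\label{eq:sector}
x\mapsto\bigl(s(x/\lambda),\ \omega^2[x_0/\lambda,x/\lambda]\bigr),
\end{equation}
where $x_0$ is one of its points. Near the sector, these coordinates and $(\zeta_1,\omega^2\zeta_2)$ are related by a uniformly bi-Lipschitz map. We measure distances and meshes in the coordinates \eqref{eq:sector}.

\begin{prop}\label{prop:sectors}
Let $S^*$ consist of a member of $\cS_1$, of $m$ labels of type $2$, and of fewer than $m$ labels of type $3$. Put $\Lambda^*=\pi_{S^*}\OO$ and $\sZ^*=\Nm_L(\lambda/\pi_{S^*})$. Let $\chi$ be a character of $\Lambda^*/\fq\Lambda^*$, where $\Nm\fq\le Q^{O(1)}$.

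Consider a family of sectors $C$, for each of which $\Lambda^*$ has mesh at most $1/z_2$. Assume that each point is within distance $O(1)$ of at most $Q^{O(1)}$ of them. Then
\[
\frac{\sX}{(\sZ^*)^2}\sum_C\Bigl|\sum_{x\in C\cap\Lambda^*}(F_j-F_j^\sharp)(x)\chi(x)\Bigr|^2
\]
is negligible.
\end{prop}

\begin{proof}
The points that occur are uniquely of the form $x=\pi_{S^*}\gamma_2\gamma_3\alpha$. Here $\gamma_2$ is a product of $m$ elements $\pi_p$ of type $2$, and $\gamma_3$ is a product of more than $m$ elements of type $3$. The three variables run independently. At the cost of a factor $Q^{O(1)}$, we fix their classes modulo $\fq$ and drop $\chi$. Let $h$ be the resulting function. Then $\|h\|_2^2\le\sZ^*\LL^{O(1)}$ and $|\widehat h|=|\Gamma_2\Gamma_3\widehat f|$, where $\Gamma_i$ is the sum over $\gamma_i$ and $f$ is as in Lemma~\ref{lem:model}.

Let $I$ be a translate of $\{|\tau_1|\le C_0,\ |\tau_2/\omega^2|\le C_0\}$, for a large constant $C_0$. Its volume is $\asymp\sX$. Let $x_i=\lambda'\exp(\zeta_{i,1}+\zeta_{i,2}\eta)$ be distinct primitive elements with $\Nm_L(x_i)\le\sY$. We claim that
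\begin{equation}\label{eq:mean}
\int_I\Bigl|\sum_ia_i\psi(\tau\cdot\zeta_i)\Bigr|^2d\tau\ll(\sX+\sY)\sum_i|a_i|^2 .
\end{equation}
Indeed, majorize $1_I$ by a function whose Fourier transform is supported in the dual box. If $\zeta_{i'}-\zeta_i$ lies in that box, then $x_{i'}/x_i$ is bounded and $[x_i,x_{i'}]\preceq x_i\bar x_i/\omega^2$. For given $i$, there are $O(1+\sY/\sX)$ possible determinants, and each belongs to $O(1)$ indices $i'$. This proves \eqref{eq:mean}.

Suppose that $|\tau|\le\sX^2$ on $I$. Let $\sY_2=\max\Nm_L(\gamma_2)$, and let $\cE\subset I$ be the set where $|\Gamma_2|>\sY_2/z_2$. Let $q$ be minimal with $\sY_2^q\ge\sX$, so that $qm\ll\LL/\ell^3$. The coefficients of $\Gamma_2^q$ are at most $(qm)!$, and their sum is at most $\sY_2^q$. Hence \eqref{eq:mean} gives
\[
\vol\cE\ll(qm)!\,z_2^{2q}=\sX^{o(1)}.
\]
On $\cE$, we use Lemma~\ref{lem:model} and $|\Gamma_2\Gamma_3|\ll\sZ^*/\sZ$. Outside $\cE$, we apply \eqref{eq:mean} to $\Gamma_3\widehat f$, with $\sY\asymp\sZ^*/\sY_2$. This exceeds $\sX$ because $\gamma_3$ has more than $m$ factors. Together, these estimates give
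\begin{equation}\label{eq:box}
\int_I|\widehat h|^2\ll(\sZ^*)^2/z_2 .
\end{equation}

Put $\delta=e^{-\ell^2}$. Rescale a fixed smooth probability density to a density $\Phi$ supported where $|\zeta_1|,|\omega^2\zeta_2|\ll\delta$. Put $\widetilde h=\sum_xh(x)\Phi(\cdot-\zeta(x))$. Plancherel's theorem, \eqref{eq:box} and the rapid decay of $\widehat\Phi$ give $\|\widetilde h\|_2^2\ll\delta^{-O(1)}(\sZ^*)^2/z_2$. A sector has volume $O(1/\sX)$ in the coordinates $\zeta$. This proves the claim with $\int_C\widetilde h$ in place of $\sum_Ch$.

The difference between these two quantities involves only points within $O(\delta)$ of both $C$ and its complement. By the assumption on the mesh, $\Lambda^*$ has at most $Q^{O(1)}\delta\sZ^*/\sX$ such points. By Cauchy--Schwarz, the sum of the squared differences is at most $Q^{O(1)}\delta\sZ^*\|h\|_2^2/\sX$.
\end{proof}

\section{An incidence estimate}\label{sec:incidence}

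The next lemma is an expansion property of the orthogonality relation in three variables. Its proof follows the pattern of Heath-Brown's bilinear estimate in \cite{HB01}.

Let $\Lambda\subset\KK^2$ be a free $\oo$-lattice of covolume $\asymp1/\sn$ and mesh at most $z_3^{-c}$, with a unimodular alternating form $[\ ,\ ]_\Lambda$. Let $\mathcal B$ be the set of products of a given number, between $1$ and $m$, of labels of type $2$. Let $U\subset\KK^2$ be a fixed cube. Let $U'$ be the part of $U$ where the first coordinate is within $1/2$ of $1$.

For a function $g$ on $(\Lambda\cap U)\times\mathcal B$, for primitive $x'\in\Lambda\cap U'$ and for $b'\in\oo$, put
\[
\cK g(x',b')=\sum_{[x,x']_\Lambda=bb'}g(x,b),
\]
where $(x,b)$ is restricted to primitive vectors of $\Lambda\oplus\oo$.

Divide $U$ into cubes $C$ of side $\asymp Q^{-C_1}$, called \emph{cells}. For a character $\chi$ of $\Lambda$, let $\mathfrak f(\chi)$ be the largest ideal $\mathfrak f$ with $\chi(\mathfrak f\Lambda)=1$. Let $e_{C,\chi}\in\ell^2(\Lambda)$ be the unit vector proportional to $\chi1_C$. Let $\sP$ be the sum of the orthogonal projections onto the $e_{C,\chi}$ with $\mathfrak f(\chi)\ne0$ and $\Nm\mathfrak f(\chi)\le Q^{C_2}$. It acts on the variable $x$.

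\begin{lemma}\label{lem:incidence}
For suitable constants $C_1,C_2$, we have $\|\cK(1-\sP)\|^2\ll\sn/Q$.
\end{lemma}

\begin{proof}
First let $g$ be supported on primitive vectors $\ba=(x,b)$. For $\bc=(x',b')$, write $\ba\perp\bc$ if $[x,x']_\Lambda=bb'$. If $\ba_1,\ba_2\perp\bc\neq0$, then the cross product
\[
\ba_1\times\ba_2=(b_2x_1-b_1x_2,\ [x_2,x_1]_\Lambda)
\]
lies in $k\bc$. It lies in $\oo\bc$ if and only if $\ba_1$ and $\ba_2$ define the same projective point modulo the content of $\bc$. This is an equivalence relation, and it always holds if $\bc$ is primitive.

Choose a Lipschitz function $W\ge1_{U'}$ with compact support on which the first coordinate is invertible. By positivity,
\[
\|\cK g\|^2\le\sum_{\bc\in\Lambda\oplus\oo}W(x')\sum_{h\in\oo}\ \sum_{\substack{\ba_1,\ba_2\perp\bc\\ \ba_1\times\ba_2=h\bc}}g(\ba_1)\overline{g(\ba_2)}.
\]
Fix $B\in\mathcal B$. The first coordinate of the equation $\ba_1\times\ba_2=h\bc$ shows that $h\preceq B$.

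Given $\ba_1$, the vector $\bc$ is determined by $x'$, which lies in a sublattice of index $\Nm b_1$. So there are $O(\sn/\Nm B)$ choices for $\bc$. Given also $\bc$ and $h$, the vector $\ba_2$ is determined modulo $\oo\ba_1$, and has $O(1)$ choices. There are $O(\Nm B/Q)$ values of $h$ for which some component of $h/B$ has size at most $1/Q$. By Schur's test, they contribute $O(\sn\|g\|^2/Q)$.

For the other $h$, we have $\Nm h\ge Q^{-O(1)}\Nm B$, and the term belonging to $h$ is
\[
\sum_{\upsilon\in(\oo/h)^\times}\ \sum_{\ba_2\equiv\upsilon\ba_1\bmod h}W\Bigl(\frac{b_2x_1-b_1x_2}h\Bigr)g(\ba_1)\overline{g(\ba_2)}.
\]
For given $\ba_1$, there are at most $Q^{O(1)}\sn$ pairs $(h,\ba_2)$. The weight varies by $O(Q^{1-C_1})$ as $x_1,x_2$ vary in given cells. For large $C_1$, we may thus replace it by a constant depending on $h$, $b_1$, $b_2$ and the two cells.

Let $g_{C,b}(a)$ be the sum of $g(x,b)$ over the $x\in C$ in a class $a\in\Lambda/h\Lambda$. For given $b_1$, there are $O(\Nm B)$ pairs $(\upsilon,b_2)$. Therefore, by Cauchy--Schwarz and Parseval's identity, the remaining terms are at most
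\[
Q^{O(C_1)}\Nm B\sum_{h,C,b,a}|g_{C,b}(a)|^2\le Q^{O(C_1)}\sn\sum_{C,b,\chi}\frac{|\langle g(\cdot,b),e_{C,\chi}\rangle|^2}{\Nm\mathfrak f(\chi)}.
\]
Here $\Nm\mathfrak f(\chi)\ll\Nm B$, and we used that $\mathfrak f(\chi)$ contains $O(\Nm B/\Nm\mathfrak f(\chi))$ of the $h$.

There are only $z_3^{o(1)}$ such characters. Since the mesh is small, distinct $e_{C,\chi}$ have inner product $O(z_3^{-c})$. Thus Bessel's inequality holds up to a constant. For large $C_2$, the terms with $\Nm\mathfrak f(\chi)>Q^{C_2}$ contribute $O(\sn\|g\|^2/Q)$.

Now let $g$ be the restriction of $(1-\sP)g_0$ to the primitive vectors. By near orthogonality, $\|g\|\ll\|g_0\|$, and the remaining coefficients of $(1-\sP)g_0$ are negligible relative to $\|g_0(\cdot,b)\|$. For each $b$, the imprimitive vectors form a proportion $O(m/z_2^2)$ of each cell. Hence the same is true for the coefficients of $g$.
\end{proof}

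\section{The dilation graph}\label{sec:graph}

We now study a piece of the operator $T$ in the coordinates given by a frame, with divisibility by labels replaced by random conditions.

Fix $\theta\in\KK$. For $x=(a,b)\in\oo^2$, put $s_\theta(x)=a+b\theta$ and $u(x)=b/s_\theta(x)$. The determinant satisfies
\begin{equation}\label{eq:det}
[x,x']=s_\theta(x)s_\theta(x')(u(x')-u(x)).
\end{equation}
Let $\cW$ be the set of primitive $x$ with $|s_\theta(x)-1|\le1/2$ and $|u(x)|\le H^2$. It has at most $H^{O(1)}$ elements. For $x\in\cW$, each value of $[x,x']$ is taken by $O(1)$ points $x'\in\cW$.

\medskip\noindent\textbf{Independent labels.}
A \emph{list} is a tuple $\pp\in\cP_2^{2m}\times\cP_3^{2m}$, and its positions are \emph{slots}. A random list has independent entries with law $\mu(p)=1/(V_i(\Nm p+1))$. For a set $E$ of slots, $p_E$ is the product of the entries in $E$.

Let $E_0$ consist of $m$ slots of each type, and let $I_2,I_3$ be the remaining slots of types $2,3$. A \emph{pattern} is a set $E=E_0\cup E_2\cup E_3$ with $\emptyset\ne E_i\subset I_i$. Unless stated otherwise, sums over $E$ run over $E_0$ and all patterns. We let $D$ denote a product of $R-r$ distinct labels of type $1$, and we write
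\[
d=Dp_{E^c}.
\]

For a pattern $E$, fix one value $B_E$ of $p_{E_2\cup E_3}$, and put $\sn=\Nm B_E\ge z_3$. Partition $\KK$ into unit cubes. Divide $\cW$ into \emph{$(d,E)$-boxes} according to the lattice $\Lambda=\oo x+d\oo^2$ and the cube containing $u(x)/(dB_E)$. Choosing a point $x_1$ of a box, we embed $\Lambda$ into $\KK^2$ by
\begin{equation}\label{eq:iota}
x\mapsto\bigl(s_\theta(x),\ [x_1,x]/(dB_E)\bigr).
\end{equation}
The covolume is $\asymp1/\sn$.

Choose $\varepsilon_E$ so that a cube of side $\varepsilon_E$ in $\KK^2$ has volume $\asymp1/(z_2\sn)$. The box is \emph{thin} if $\Lambda$ has a non-zero vector of norm at most $\varepsilon_E$. Otherwise, $\Lambda$ has mesh $O(z_2\varepsilon_E)\le z_3^{-c}$, by Minkowski's second theorem. For finite $v_0$, one applies that theorem to the $\ZZ$-lattice of vectors of $v_0$-adic norm at most $\varepsilon_E$.

To a box that is not thin, we apply Section~\ref{sec:incidence} with $[\ ,\ ]_\Lambda=[\ ,\ ]/d$. We take $U$ so large that $U'$ contains the box, as well as every $x'\in\cW$ with $[x,x']=dp_{E_2\cup E_3}$ for some $x$ in the box and some choice of entries. Each $x'\in\cW$ lies in $\Lambda\cap U'$ for $O(1)$ of the $(d,E)$-boxes.

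For lists $\pp,\pp'$ that agree outside $E$, we define $\kappa_{D,E}(x,\pp;x',\pp')$ as follows.
\begin{itemize}
\item For $E=E_0$, it is the indicator function of $[x,x']=d$.
\item For a pattern $E$, it is $(-1)^{\#E+1}$ times the entry of $\cK\sP$ from $(x,p_{E_2})$ to $(x',p'_{E_3})$, formed for the box of $x$. It is $0$ if that box is thin or $x'\notin\Lambda\cap U'$.
\end{itemize}
The entries of $\sP$ are at most $Q^{O(1)}/\sn$, and each entry of $\cK\sP$ is a sum of $O(1)$ of them. Therefore
\begin{equation}\label{eq:kernel}
|\kappa_{D,E}|\le Q^{O(1)}\nu_E([x,x']/d),
\end{equation}
where $\nu_E$ is the uniform probability measure on $\{\pm1\}$ for $E=E_0$, and on $\{h\in\oo:h\preceq B_E\}$ for a pattern. In both cases, $\nu_E(p\oo)\ll1/z_2$ for all labels $p$ of type $2$ or $3$.

Functions of $(x,\pp)$ carry the norm $\|\varphi\|^2=\sum_x\EE|\varphi(x,\pp)|^2$. In expectations involving $E$, the list $\pp'$ is obtained from $\pp$ by drawing the entries in $E$ afresh.

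\begin{lemma}\label{lem:ideal}
Fix $D$. Let $\varphi,\varphi'$ be invariant under permutations of slots of the same type. Assume that $\varphi(x,\pp)=0$ whenever $x$ lies in a thin $(d,E)$-box for some pattern $E$. Then
\[
\Bigl|\sum_E\sum_{x,x'}\EE\,\kappa_{D,E}\,\varphi(x,\pp)\overline{\varphi'(x',\pp')}\Bigr|\le\frac\epsilon4\|\varphi\|\|\varphi'\|.
\]
\end{lemma}

\begin{proof}
Let $\Pi_E$ be the orthogonal projection that averages over the slots in $E$. Let $T_0$ be the operator that keeps $\pp$ fixed and joins $x$ to $x'$ when $[x,x']=Dp_{I_2\cup I_3}$. It has norm $O(1)$. The term $E=E_0$ equals $\langle T_0\Pi_{E_0}\varphi,\Pi_{E_0}\varphi'\rangle$.

Divide the slots of type $3$ into two halves $I,I'$. The $\binom{2m}m$ projections $\Pi_I\prod_{i\in I'}(1-\Pi_i)$ obtained in this way are mutually orthogonal. By symmetry, they send $\varphi$ to vectors of equal norm. Expanding the product for $I'=I_3$ gives
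\[
\Bigl\|\Pi_{E_0}\varphi+\sum_{\emptyset\ne E_3\subset I_3}(-1)^{\#E_3}\Pi_{E_0\cup E_3}\varphi\Bigr\|\le\binom{2m}m^{-1/2}\|\varphi\|.
\]
We treat $\varphi'$ in the same way, using the slots of type $2$. Up to $o(\epsilon)\|\varphi\|\|\varphi'\|$, the term $E=E_0$ is thus the sum over all patterns of
\[
(-1)^{\#E}\langle T_0\Pi_{E_0\cup E_3}\varphi,\ \Pi_{E_0\cup E_2}\varphi'\rangle .
\]

Fix a pattern $E$ and the entries outside $E$. The first function then depends only on $(x,b)$ with $b=p_{E_2}$, and it vanishes on thin boxes. The second depends only on $(x',b')$ with $b'=p_{E_3}$. They are paired when $[x,x']=dbb'$. On each box, this is the bilinear form of $\cK$, applied to the two functions multiplied by the probabilities of $b$ and $b'$. The product of these probabilities is at most $Q^{o(1)}/\sn$.

Adding the term $E$ of the statement replaces $\cK$ by $\cK(1-\sP)$. By Lemma~\ref{lem:incidence}, the result is at most $Q^{-1/2+o(1)}\|\varphi\|\|\varphi'\|$. There are fewer than $4^m$ patterns.
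\end{proof}

\medskip\noindent\textbf{Labels that divide.}
An \emph{environment} $\xi$ assigns a point $\xi_p\in\mathbb P^1(\oo/p)$ to every label. For $x\in\cW$, let $S(x)$ be the set of labels $p$ for which $x$ reduces to $\xi_p$. If $S(x)$ and $S(x')$ are configurations, put
\[
M_E(x,x')=\binom Rr^{-1}\frac1{(2m)!^2V_E}\sum_{D,\pp,\pp'}\kappa_{D,E}(x,\pp;x',\pp').
\]
Here $D$ is composed of labels in $S(x)\cap S(x')$. The lists $\pp,\pp'$ enumerate $S(x)\setminus\cP_1$ and $S(x')\setminus\cP_1$ and agree outside $E$. The number $V_E$ has one factor $V_i$ for each slot of type $i$ in $E$.

By \eqref{eq:kernel} and Schur's test, $\|M_E\|\le Q^{O(1)}$. Every common label of $x$ and $x'$ divides $[x,x']$. Hence a non-zero entry of $M_{E_0}$ comes from one $D$ and $m!^6$ pairs of lists, and $M_{E_0}$ is given by the same formula as $T$.

Such a point $x$ is \emph{degenerate} if it lies in a thin $(d,E)$-box for some pattern $E$, some $D$ composed of labels in $S(x)$, and some enumeration $\pp$. Let $\cV$ be the set of $x$ for which $S(x)$ is a configuration and $x$ is not degenerate. Let $M$ be the restriction of $\sum_EM_E$ to $\cV\times\cV$.

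\begin{prop}\label{prop:moment}
If the $\xi_p$ are independent and uniformly distributed, then $\EE\tr(M^*M)^J\le\#\cW\cdot\epsilon^{2J}$.
\end{prop}

\begin{proof}
We fix $\xi_p$ for $p\in\cP_1$, and discard all $x$ that do not have exactly $R$ labels of type $1$. Let $\cW_D$ be the set of remaining $x$ for which $S(x)$ contains the factors of $D$. Each $x$ lies in $\binom Rr$ of these sets. In the rest of the proof, $p$ has type $2$ or $3$.

\medskip\noindent\textbf{Step 1: the neighbors of a point are spread out modulo $p$.}
Fix $E$, and put
\[
K_\pp(x,x')=\binom Rr^{-1}\sum_{D:\ x,x'\in\cW_D}\nu_E([x,x']/d).
\]
This is symmetric, has row sums $O(1)$, and depends only on the entries of $\pp$ outside $E$. We claim that, if $p$ is not among these entries and $l\in\mathbb P^1(\oo/p)$, then
\begin{equation}\label{eq:spread}
\sum_{x'\text{ reducing to }l}K_\pp(x,x')\ll\binom Rr^{-1}+\frac1{z_2}.
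\end{equation}
The values $h=[x,x']/d$ that are divisible by $p$ contribute $O(1/z_2)$. For any other $h$, we show that at most one pair $(D,x')$ contributes.

Let $(D_1,x_1)$ and $(D_2,x_2)$ be distinct pairs with $[x,x_i]=D_ip_{E^c}h$. If $x_1,x_2$ were proportional, then $D_1/D_2$ would be a unit, and the pairs would coincide. So $[x_1,x_2]\ne0$. Let $D_{12}$ be the product of the common labels of $D_1$ and $D_2$. Computing in a basis that contains $x$ gives $[x_1,x_2]=D_{12}p_{E^c}hh'$ with $h'\in\oo$. Each $D_i/D_{12}$ has at most $r$ factors, so \eqref{eq:det} yields $0<\Nm h'\le z_1^{O(r)}<z_2$. Hence $p\nmid[x_1,x_2]$, which proves \eqref{eq:spread}.

\medskip\noindent\textbf{Step 2: a bound for vectors of small influence.}
Consider random vectors $F=(F_x(\xi))_x$ with $F_x(\xi)=0$ unless $x\in\cV$. Writing $\EE_p$ for the average over $\xi_p$, put
\[
\|F\|^2=\sum_x\EE|F_x|^2,\qquad\|F\|_*^2=\|F\|^2+\sum_p\|F-\EE_pF\|^2 .
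\]
We claim that
\begin{equation}\label{eq:influence}
|\EE\,M(F,F')|\le\frac\epsilon4\|F\|\|F'\|+O\bigl(e^{-c\ell^2}\|F\|_*\|F'\|_*\bigr).
\end{equation}

For a list with distinct entries, let $\xi^{x,\pp}$ arise from $\xi$ by resetting $\xi_p$ to the reduction of $x$ for each entry $p$. Put $\varphi_\xi(x,\pp)=F_x(\xi^{x,\pp})$, and put $\varphi_\xi=0$ on other lists. Define $\varphi'_\xi$ from $F'$ in the same way. Since $\xi_p$ takes each value with probability $V_i\mu(p)$, we have
\[
\|F\|^2=\varrho\,\EE\|\varphi_\xi\|^2,\qquad\text{where }\varrho=(V_2V_3)^{2m}/(2m)!^2=Q^{-o(1)}.
\]
For each $\xi$ and $D$, Lemma~\ref{lem:ideal} applies to the restrictions of $\varphi_\xi,\varphi'_\xi$ to $\cW_D$. By Cauchy--Schwarz,
\begin{equation}\label{eq:annealed}
\varrho\binom Rr^{-1}\sum_{D,E}\ \sum_{x,x'\in\cW_D}\EE\,\kappa_{D,E}\,\varphi_\xi(x,\pp)\overline{\varphi'_\xi(x',\pp')}
\end{equation}
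has absolute value at most $\epsilon\|F\|\|F'\|/4$.

From \eqref{eq:annealed} and from $M$, we remove the terms in which some label occurs in the slots $E$ of both $\pp$ and $\pp'$. In \eqref{eq:annealed}, this event has negligible probability given either list. In $M$, such a label divides $[x,x']/d$, so the removed part has negligible row and column sums. By \eqref{eq:kernel} and Schur's test, both changes are negligible multiples of $\|F\|\|F'\|$.

After this removal, we condition on the values $\xi_p$ at the entries of both lists. This shows that $\EE\,M(F,F')$ is given by \eqref{eq:annealed} with
\[
a_0=F_x(\xi^{x,\pp}),\quad a_0'=F'_{x'}(\xi^{x',\pp'})\quad\text{replaced by}\quad a=F_x(\xi''),\quad a'=F'_{x'}(\xi''),
\]
where $\xi''$ results from both resettings. The resettings are compatible if $\kappa_{D,E}\ne0$, because $d$ then divides $[x,x']$.

If $aa'\ne0$ or $a_0a_0'\ne0$, then $x$ and $x'$ each have at most $12m$ labels of types $2,3$ in $\xi$. Fix $E$, and let $\mathbf E$ denote $\sum_{x,x'}\EE K_\pp(x,x')(\cdot)$, restricted to this event and to distinct labels. We have $\mathbf E|a_0|^2\le Q^{o(1)}\|F\|^2$. By \eqref{eq:kernel}, Cauchy--Schwarz and symmetry, \eqref{eq:influence} follows once we show that $\mathbf E|a-a_0|^2$ is a negligible multiple of $\|F\|_*^2$.

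We reset the entries of $\pp'$ in $E$ one at a time. Then $a-a_0$ is a sum of at most $4m$ differences $F_x(\widetilde\xi^{\,x',p})-F_x(\widetilde\xi)$, where $\widetilde\xi$ contains the earlier resettings. In $\widetilde\xi$, both points have at most $20m$ labels of types $2,3$. Averaging over an earlier label with law $\mu$ and resetting it amounts to summing, with weight $1/V_i$, over the labels that $x$ or $x'$ has in a uniformly random environment. There are at most $(20m)^{8m}=Q^{o(1)}$ choices for all the earlier labels. So each difference contributes at most
\[
Q^{o(1)}\sum_x\EE\max_\pp\sum_{p\notin\pp}\mu(p)\sum_{x'}K_\pp(x,x')\,|F_x(\xi^{x',p})-F_x(\xi)|^2 .
\]
The last factor depends only on the reduction of $x'$ modulo $p$. By \eqref{eq:spread}, the expression is at most a negligible multiple of
\[
\sum_p\mu(p)(\Nm p+1)\|F-\EE_pF\|^2\le\ell^{O(1)}\|F\|_*^2 .
\]

\medskip\noindent\textbf{Step 3: iteration.}
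Fix $x_0\in\cW$. Let $F^{(0)}$ be the indicator function of $\{x_0\}\cap\cV$. Obtain $F^{(1)},\dots,F^{(J)}$ by applying $M$ and $M^*$ alternately. For a set $Z$ of labels, put
\[
F_Z=\prod_{p\in Z}(1-\EE_p)\prod_{p\notin Z}\EE_p\,F .
\]
These components are orthogonal, and $\|F\|_*^2=\sum_Z(1+\#Z)\|F_Z\|^2$.

Each $F^{(j)}_x$ is a sum over at most $H^{O(J)}$ walks of functions $\Phi(\xi)$ bounded by $H^{O(J)}$. Such a function takes the same value for all $\xi_p$ that are not the reduction of a point of the walk. Let $O_p$ be the operator that resets $\xi_p$ to one of these values, so that $1-\EE_p=(1-\EE_p)(1-O_p)$. The function $\prod_{p\in Z}(1-O_p)\Phi$ is bounded by $2^{\#Z}\|\Phi\|_\infty$. It vanishes unless every $\xi_p$ with $p\in Z$ is the reduction of a point of the walk. Therefore
\[
\sum_Z2^{\#Z}\EE|\Phi_Z|^2\le\|\Phi\|_\infty^2\prod_p\Bigl(1+\frac{8(J+1)}{\Nm p}\Bigr)\le H^{O(J)}=\exp(O(\LL^{9/20})).
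\]
Separating the sets with $\#Z>\LL$, we obtain
\[
\|F^{(j)}\|_*\le2\LL^{1/2}n_j,\qquad\text{where } n_j=\max(\|F^{(j)}\|,e^{-\sqrt\LL}).
\]
Applying \eqref{eq:influence} to $F^{(j)}$ and $F^{(j+1)}$ gives $\|F^{(j+1)}\|^2\le\epsilon n_jn_{j+1}$. Hence $n_{j+1}\le\max(\epsilon n_j,e^{-\sqrt\LL})$, and so $n_J\le\epsilon^J$. The sum of $\|F^{(J)}\|^2$ over $x_0$ is the expected trace.
\end{proof}

\section{Comparison with the model}\label{sec:comparison}

\begin{proof}[Proof of Proposition~\ref{prop:error}]
We bound $T(F,G)$ for $F=F_1-F_1^\sharp$ and $G=F_2$. The term $T(F_1^\sharp,F_2-F_2^\sharp)$ is treated identically, after exchanging the two variables and changing the sign of $[\ ,\ ]$. By the fourth moment bounds, a set whose size is a negligible multiple of $\sM$ contributes a negligible multiple of $\sM$ to $\|F\|_2^2$ and $\|G\|_2^2$.

Divide the primitive points of $\Omega$ into \emph{blocks} $\fB$ according to the cube of side $H$ that contains $[\lambda,x]/s(x/\lambda)$. Let $F_\fB$ be the restriction of $F$ to $\fB$. Let $G_\fB$ be the restriction of $G$ to the $O(1)$ blocks whose cubes are within $O(H)$ of that of $\fB$. The analogue of \eqref{eq:det} gives
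\[
T(F,G)=\sum_\fB T(F_\fB,G_\fB).
\]

For each block, choose a frame $(x_0,x_0^*)$ with $x_0\in\fB$ and bounded slope. It identifies $\OO$ with $\oo^2$, and it defines the environment $\xi_p=\pi_p\OO/p\OO$. Partition $\KK$ into cubes of side $H^{-3}$ with marked points, and let $\theta$ be the marked point of the cube containing the slope. We apply Section~\ref{sec:graph} to $\theta$ and $\xi$. The supports of $F_\fB$ and $G_\fB$ lie in $\cW$, and there $T=M_{E_0}$.

\medskip\noindent\textbf{Step 1: bad blocks.}
Call a block \emph{bad} if $\|M\|>2\epsilon$. Fix $\theta$, and average $\tr(M^*M)^J$ over all frames with $x_0\in\Omega$ and slope in the cube of $\theta$. Expand the trace according to the closed walks and the sets $S(x)$ at their points. This gives $\exp(O(\LL^{9/20}))$ terms, with coefficients satisfying the same bound.

Each term prescribes $\xi_p$ for $O(JR)$ labels and excludes at most $2J$ values for every other label. By Lemma~\ref{lem:frames} and Brun's sieve, its frequency among the frames differs by $O(e^{-\sqrt\LL})$ from its probability in a random environment. By Proposition~\ref{prop:moment}, the average of the trace is at most $H^{O(1)}\epsilon^{2J}$.

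Hence the bad blocks contain at most $\Nm_L(\lambda)H^{O(1)}4^{-J}$ points in total. As $\Nm_L(\lambda)\le H^{O(1)}\sZ$, this is a negligible multiple of $\sM$.

\medskip\noindent\textbf{Step 2: degenerate points.}
Suppose that $x=\alpha\pi_S$ lies in a thin $(d,E)$-box for some block. Let $(x,x^*)$ be a frame of bounded slope $\theta_x$. Write the short vector as $ax+hdx^*$. The coordinates \eqref{eq:iota} differ from $(s(\cdot/\lambda),[x,\cdot]/(dB_E))$ by a bounded linear map with bounded inverse. Thus
\[
|h/B_E|\ll\varepsilon_E,\qquad|a+hd\theta_x|\ll\varepsilon_E,\qquad h\neq0 .
\]
Multiplication by $hd$ preserves Haar measure on $\KK/\oo$. Summing over $h$, we find that $\theta_x$ lies in a union of cubes of side $H^{-3}$ of total volume $O(1/z_2)$.

By Lemma~\ref{lem:frames}, there are $O(\sZ/z_2)$ such $x$ for given $S,d,E$. For given $S$, there are $\exp(O(\ell^2))$ pairs $(d,E)$. So the number of degenerate points in the supports is a negligible multiple of $\sM$.

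Recall that $\|M_E\|\le Q^{O(1)}$. Steps 1 and 2 therefore show that
\[
T(F,G)=-\sum_{E\text{ pattern}}\ \sum_{\fB\text{ not bad}}M_E(F_\fB,G_\fB)+O(\epsilon\,\sM\LL^{O(1)}).
\]
It remains to prove, for each pattern $E$, that
\[
\Xi=\sum_\fB\sum_{x'}\Bigl|\sum_xM_E(x,x')F_\fB(x)\Bigr|^2
\]
is a negligible multiple of $\sM$.

\medskip\noindent\textbf{Step 3: the smoothed terms.}
Let $S_d$ be the set of labels dividing $d$. Only boxes $\fb$ with lattice $\pi_{S_d}\OO$ that are not thin contribute. We group the points $x$ and the lists $\pp$ according to the set $S^*$ consisting of $S(x)\cap\cP_1$ and the entries of $\pp$ outside $E_0\cup E_3$. This set contains $S_d$, has the shape required in Proposition~\ref{prop:sectors}, and together with $d$ it determines $p_{E_2}$. The number of lists giving a specified $S^*\subset S(x)$ does not depend on $x$.

For such a box, put
\[
\Delta(\fb)=\sum_{S^*\supset S_d}\ \sum_{C,\chi}\ \Bigl|\sum_{x\in C\cap\fb\cap\fB\cap\pi_{S^*}\OO}F(x)\chi(x)\Bigr|,
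\]
where $C$ and $\chi$ run over the cells and characters in the definition of $\sP$. The inner sum in $\Xi$ is at most
\[
Q^{O(1)}\binom Rr^{-1}\sum_{S_d\subset S(x')}\ \sum_{\fb:\ x'\in\Lambda\cap U'}\frac{\Delta(\fb)}\sn .
\]
This has at most $\binom RrQ^{o(1)}$ terms, and each box occurs for $O(\sn)$ points $x'$. Hence
\[
\Xi\le Q^{O(1)}\binom Rr^{-1}\sum_d\sum_{\fB,\fb}\frac{\Delta(\fb)^2}\sn .
\]

For the $d$ that occur, $\lambda\bar\lambda$ and $\omega^2dB_E$ are comparable at every place of $S_0$. This has two consequences.

First, the number of sets $S^*\supset S_d$ is $\ll\Nm_L(\pi_{S^*}/\pi_{S_d})\asymp\sn\sX/\sZ^*$.

Second, the coordinates \eqref{eq:iota} and \eqref{eq:sector} are boundedly equivalent. So the inequalities that define $C\cap\fb\cap\fB$ cut out a sector. As $\fB,\fb,C$ vary, these sectors satisfy the overlap condition of Proposition~\ref{prop:sectors}. The mesh condition holds because $\fb$ is not thin and $\pi_{S^*}\OO$ has index $z_3^{o(1)}$ in $\pi_{S_d}\OO$.

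For given $d$, there are $Q^{O(1)}$ characters $\chi$. Cauchy--Schwarz and Proposition~\ref{prop:sectors} now bound $\Xi$ by a negligible multiple of
\[
\binom Rr^{-1}\sum_d\sum_{S^*\supset S_d}\sZ^*\le2^m\sum_{S^*}\sZ^* .
\]
Finally, $\sZ^*\le Q^{o(1)}\sZ\cdot\#\{S\in\cS:S\supset S^*\}$, and each $S$ contains at most $2^{4m}$ sets $S^*$. So the last expression is at most $Q^{o(1)}\sM$. This proves Proposition~\ref{prop:error}, and with it Theorems~\ref{thm:main} and~\ref{thm:torsor}.
\end{proof}

\section{Higher degree and several variables}\label{sec:more}

In this section, we use that the complement of a closed subset of codimension at least $2$ in affine space satisfies strong approximation off any one place \cite[Lemma~2.1]{Wei21}. We let $\Sigma\supset S_0$ be a large finite set of places, containing those at which we approximate.

\begin{cor}
Theorem~\ref{thm:main} remains true for a separable polynomial $P=P_0P_1$ of any degree, if $P_0$ is quadratic and $K$ embeds over $k$ into each field factor of $L_1=k[t]/(P_1)$.
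\end{cor}

\begin{proof}
We have $L_1\otimes_kK=L_1\times A_1$. Hence $Y_\rho$ is given by equation \eqref{eq:Y} for $P_0$, with some parameter $\rho_0$, together with
\[
t-\eta_1=\rho_1aN_{A_1/L_1}(y_1).
\]
Condition \eqref{eq:local} for $\rho_0$ follows as in the proof of Theorem~\ref{thm:main}. Here we use that $P_1$ has no real root at $v_0$ if (b) holds and (a) fails.

Take an adelic point of $Y_\rho$ whose coordinates $a,y_1$ are invertible at $\Sigma$. Choose an invertible $y_1\in A_1$ that is close to it at $\Sigma\setminus\{v_0\}$ and integral outside $\Sigma$. We can arrange that at most one geometric coordinate of $y_1$ vanishes modulo each $\fp\notin\Sigma$.

If a coordinate vanishes modulo $\fp$, it belongs to a root of $P_1$ in $k_\fp$, and we require $t$ to be very close to this root. Then $P_0(t)$ is a unit at $\fp$, so the equation for $P_0$ has an integral solution there. Theorem~\ref{thm:torsor} solves the equation for $P_0$ with all these conditions. The resulting $a$ is integral outside $\Sigma$ and close to the given values at $\Sigma\setminus\{v_0\}$.
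\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:several}]
Write $P=P_2t_1^2+P_1t_1+P_0$ and $\Delta=P_1^2-4P_0P_2$. We may assume that $PP_2\Delta\neq0$ at the given local points.

Since $P$ is geometrically irreducible, the common zeros of $P_0,P_1,P_2$ have codimension at least $2$, and $\Delta$ has a geometric factor of odd multiplicity. Reduce a general algebraic point of this factor modulo a large prime $\fp\notin\Sigma$ that splits completely in $K$ and in its field of definition. A suitable lift is a $\fp$-integral point at which $\Delta$ has odd valuation, $P_2\neq0$, and some $P_i$ is a unit.

Choose $(t_2,\dots,t_s)$ over $k$ close to this point and to the given ones, and integral outside $\Sigma$, such that some $P_i$ is a unit at each prime outside $\Sigma$. The fiber $X'$ is a variety as in Theorem~\ref{thm:main}. It has points close to the given ones, a point at $v_0$, and integral points with $P$ a unit at all primes outside $\Sigma$. We show that the point at $\fp$ can be chosen so that the Brauer--Manin conditions hold.

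The prime $\fp$ ramifies in the splitting field $L$ of the specialized polynomial. In the compositum of $L$ and the Galois closure of $K$, its decomposition group is central of order $2$. This group acts by $-1$ on $\Pic(X'_\kbar)\cong\ZZ^{n-1}$, because it exchanges the two components of each principal divisor $\{z_j=0\}$. By inflation--restriction, $\Br_1(X')/\Br_0(X')$ injects into the corresponding group over $k_\fp$, which is $(\ZZ/2\ZZ)^{n-1}$.

Over $k_\fp$, the equation is $P=z_1\cdots z_n$, and the quaternion algebras $(z_j,L_\fp/k_\fp)$ are unramified on $X'$. Some units of $k_\fp$ are not norms from $L_\fp$. By multiplying the $z_j$ by units with product $1$, we can therefore change any even number of the invariants of these algebras. So the algebras generate the local group, and each of its characters is realized by changing the integral point at $\fp$. After a suitable change, Theorem~\ref{thm:main} applies to $X'$.
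\end{proof}

\begin{example}
Let $K$ be any number field, let $k=\QQ$ and let $P(t)=t^2+1$. The pair $(\rho,\xi)=(-\eta,1)$ solves \eqref{eq:pair}, the variety $Y_\rho$ has the integral point $(0,1)$, and \eqref{eq:local} holds at the real place. By Theorem~\ref{thm:torsor}, there are at least $B^{1-o(1)}$ positive integers $t\le B$ for which $t^2+1$ is the norm of an algebraic integer of $K$.
\end{example}

\end{document}
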